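\documentclass{amsart}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Essential state surfaces and the primeness of knots and links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ozawa proved that an adequate and homogeneous Kauffman state gives an essential spanning surface.
We weaken the hypothesis of this theorem and strengthen its conclusion.
In particular, a connected diagram without nugatory crossings which has such a state represents a prime link if and only if the diagram is prime.
This answers Ozawa's question on primeness, proves the primeness conjecture for semiadequate diagrams, and proves Cromwell's conjecture for all homogeneous diagrams.
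We also give a necessary and sufficient condition for the surface of an arbitrary state to be essential.
\end{abstract}

\maketitle

\section{Introduction}

In 1984, Menasco \cite{M} showed that a prime alternating diagram represents a prime link, and in 1993, Cromwell \cite{C2} showed the same for positive braids.
Alternating and positive diagrams both have a state $\sigma$ which is adequate and homogeneous.
Ozawa \cite{O2} proved that the surface of any such state is $\pi_1$-essential, deduced that triviality and splittability can be read from the diagram, and asked whether primeness can be read as well.
In this paper, we show that it can, and we extend both essentiality and primeness to a class of states which need not be homogeneous.
For arbitrary states, we characterize essentiality exactly.

We work with piecewise linear objects.
Section 2 contains the definitions, the statements and a comparison with earlier work.
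In Section 3, we cut the 3-sphere along several disks for each state loop and study how a decomposing sphere meets them.
The theorems are proved in Section 4, and Section 5 records what remains open.

\section{Definitions, Examples and Results}

Let $D$ be a connected diagram, with at least one crossing, of a knot or link $K$ on $S^2\subset S^3$.
A {\em state} $\sigma$ assigns a sign to each crossing, and smoothing the crossings according to these signs gives the {\em state loops}.
The {\em state surface} $F_\sigma$ consists of disjoint disks below $S^2$ bounded by the state loops, together with a half twisted band at each crossing.
The {\em state graph} $G_\sigma$ has a vertex for each state loop and a signed edge for each band.
We use the same letter for a state loop and its vertex.
As in \cite{O2}, $D$ is {\em $\sigma$-adequate} if no edge of $G_\sigma$ joins a vertex to itself, and {\em $\sigma$-homogeneous} if the sign is constant on each (maximal) block of $G_\sigma$.
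A spanning surface is {\em $\pi_1$-essential} if, in the exterior of $K$, it is $\pi_1$-injective, $\partial$-$\pi_1$-injective and not $\partial$-parallel.

The diagram $D$ is {\em prime} if every simple closed curve meeting it transversely in two points has no crossing on one of its sides.
The link $K$ is {\em prime} if it is not the trivial knot and every sphere meeting it transversely in two points bounds a ball which meets $K$ in an unknotted arc.

The crossings of a block $B$ lie in one component of the complement of the state loops.
Hence the loops of $B$ bound disjoint disks in $S^2$ on the sides away from these crossings.
These disks and the bands of $B$ form a checkerboard surface $F_B$.
We regard $B$ as its Tait graph, a plane graph whose faces are the white regions.
A vertex is {\em mixed} in $B$ if it meets edges of $B$ of both signs.
We say that $D$ is {\em $\sigma$-sparse} if every block $B$ satisfies the following.
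\begin{enumerate}
\item[(S1)] No edge path of length $1$ or $2$ in $B$ without backtracking has both ends at mixed vertices. (The two ends are allowed to coincide.)
\item[(S2)] If edges $vu$ and $vu'$ of opposite signs form a corner of a face $a$ at $v$, then $a$ is the only face of $B$ containing both $u$ and $u'$.
\end{enumerate}

\begin{example}
A diagram is $\sigma$-homogeneous exactly when no block has a mixed vertex, and then it is $\sigma$-sparse.
So homogeneous diagrams \cite{C1}, with the Seifert state, and semiadequate diagrams, with a constant state, are $\sigma$-adequate and $\sigma$-sparse.
\end{example}

\begin{example}
Take a $2$-connected plane graph of minimum degree at least $3$, and replace each edge by a path of at least three edges of one sign, chosen freely for each path.
The result satisfies (S1) and (S2).
Compare the generalized pretzel surfaces of Ozawa--Rubinstein \cite{OR}.
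Long twists are not needed everywhere: the graph of the cube with positive edges, with one edge replaced by a path of three negative edges, also satisfies (S1) and (S2).
\end{example}

Our main theorem is the following.

\begin{theorem}\label{main}
Let $D$ be $\sigma$-adequate and $\sigma$-sparse.
\begin{enumerate}
\item The state surface $F_\sigma$ is $\pi_1$-essential.
\item Suppose also that $D$ has no nugatory crossing and that no cut vertex of $G_\sigma$ is mixed in any block.
Then $K$ is prime if and only if $D$ is prime.
\end{enumerate}
\end{theorem}

When there are no mixed vertices, part (1) is \cite[Theorem 2.8]{O2}, and part (2) becomes the next statement.
It settles the case of primeness in \cite[Section 5, Problem (2)]{O2}.

\begin{corollary}\label{cor}
Let $D$ be a connected diagram without nugatory crossings which is $\sigma$-adequate and $\sigma$-homogeneous for some state $\sigma$.
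Then $K$ is prime if and only if $D$ is prime.
In particular, this holds for all semiadequate diagrams and all homogeneous diagrams which are connected and have no nugatory crossings.
\end{corollary}

\begin{remark}
The earlier cases of Corollary \ref{cor} known to us are as follows.
\begin{enumerate}
\item For the Seifert state, it was proved for alternating diagrams \cite{M}, positive braids \cite{C2}, positive diagrams \cite{O1} and homogeneous braids \cite{FLO1}.
The strongest result, due to Feller--Lewark--Orbegozo Rodriguez \cite[Theorem 6.2]{FLO2}, contains all of these.
It treats alternative diagrams, in which the sign is constant on each complementary region of the Seifert circles.
A homogeneous diagram may have blocks of both signs in one region.
\item For semiadequate diagrams, Futer--Kalfagianni--Purcell proved that a prime link has a prime diagram \cite{FKP1}, and proved the converse under a restriction on the $2$-edge cycles of $G_\sigma$ \cite{FKP2}.
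The unrestricted converse is \cite[Problem 10.6]{FKP1}, and is stated as a conjecture in \cite{FKP2}.
\end{enumerate}
In another direction, Kindred \cite{K1} strengthened \cite[Theorem 2.8]{O2} quantitatively, for the same class of states as in \cite{O2}.
\end{remark}

Essentiality of $F_\sigma$ alone does not imply the conclusion of Theorem \ref{main} (2).

\begin{example}\label{sharp}
Join two vertices $l,l'$ through three further vertices $u,m,v$.
Each of $u,v$ has two positive edges to $l$ and one to $l'$, and $m$ has a positive edge to $l$ and a negative edge to $l'$.
This plane graph is $2$-connected, so it is the Tait graph of a prime diagram, and the checkerboard state is adequate.
The two half twists at $m$ cancel, and so the checkerboard surface is a boundary sum of two fiber surfaces of the trefoil.
It is $\pi_1$-essential, but the knot is composite.

Cromwell \cite{C2} conjectured that primeness is visible whenever Seifert's algorithm gives a surface of minimal genus.
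That general form was already disproved by Stoimenow; see \cite[Section 1]{FLO1}.
Corollary \ref{cor} proves it for homogeneous diagrams.
\end{example}

For essentiality itself, every hypothesis on $\sigma$ can be removed at the cost of a less visual condition.
We define a directed graph $\Gamma_\sigma$ whose edges are labeled by regions of $D$.
Begin with a vertex for each of the two sides in $S^2$ of each state loop.
Take a crossing $c$ and one of the two directions along its overstrand.
In this direction, the overstrand passes from an edge $e$ of $D$ to an edge $e'$, which lie on state loops $l$ and $l'$.
Let $a$ be the region adjacent to $e$ on the side of $l$ facing $c$, and let $a'$ be the region adjacent to $e'$ on the side of $l'$ away from $c$.
Add a new vertex, and edges labeled $a$ and $a'$ from it to these two sides respectively.
Do this for every crossing and both directions.

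A {\em fold} identifies two distinct edges which have the same label and share their initial or their terminal vertex.
It is {\em collapsing} if they share both.
If $D$ has $n$ crossings, then $\Gamma_\sigma$ can be folded at most $4n$ times.

\begin{theorem}\label{criterion}
Let $\sigma$ be any state, and fold $\Gamma_\sigma$ in any order until no fold is possible.
Then $F_\sigma$ is $\pi_1$-injective if and only if no collapsing fold occurs.
In that case $F_\sigma$ is $\pi_1$-essential, except when $G_\sigma$ has exactly one cycle and the signs on that cycle sum to $\pm1$.
\end{theorem}

\begin{remark}
Theorem \ref{criterion} is an application of Stallings' folds \cite{S}.
Similar free group computations were used in \cite{GNS,GP} to detect fibered state surfaces.
The main work of this paper is Theorem \ref{main} (2), and its proof borrows three ideas.
The counting of markers comes from \cite[Lemma 3.4]{O2} and \cite{K1}.
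Lemma \ref{disk} is in the spirit of \cite{M}.
Comparing systems of chords in a summing disk, with positive and negative summands veering in opposite directions, is an idea of \cite{FLO1,FLO2}.
The new step is to give each block its own sector around a state loop and to reorder the sectors by sign.
This needs neither orientability nor any relation between the signs of different blocks.
\end{remark}

\section{Lemmas}

For a spanning surface $F$, let $H(F)$ be $S^3$ cut open along $F$.
Its boundary contains a copy of $\partial F$, whose complement $\widetilde F$ double covers the interior of $F$.
We recall the following; see \cite[Sections 2--4]{O2} and \cite[Section 2]{K2}.

\begin{lemma}\label{known}
\begin{enumerate}
\item A state surface $F$ is $\pi_1$-injective if and only if each component of $\widetilde F$ is $\pi_1$-injective in $H(F)$.
\item A $\pi_1$-injective state surface is $\pi_1$-essential unless it is a M\"obius band bounded by the trivial knot.
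\item The surface $F_\sigma$ is an iterated Murasugi sum of the surfaces $F_B$, and a Murasugi sum of $\pi_1$-essential surfaces is $\pi_1$-essential.
\end{enumerate}
\end{lemma}

In the next two lemmas, $B$ is a block with at least two edges which satisfies (S1) and (S2).
Every face of $B$ is bounded by a cycle, so it has at most one corner at each vertex.
Each band meets two state loops in arcs, called its {\em feet}.
Removing the feet of the bands of $B$ from a loop $l$ of $B$ leaves the {\em $B$-gaps} of $l$.
Each gap borders one face, and different gaps of $l$ border different faces.

Each disk of $F_B$ has an upper and a lower side.
The faces of $B$ cut $H(F_B)$ into two balls.
We record a path in $H(F_B)$ by the sequence of faces it crosses.
This is a word in the free product of groups of order two, one for each face, and a closed path is null-homotopic exactly when its word is trivial.
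A path on $\partial H(F_B)$, pushed slightly inside, is read as follows.
\begin{itemize}
\item Crossing $\partial F_B$ at a gap reads the face which that gap borders.
\item Leaving an upper side along a band reads the face on the left if the band is positive, and the face on the right if it is negative. The path arrives at a lower side.
\item Leaving a lower side along a band reads the other face. The path arrives at an upper side.
\end{itemize}
Our results are symmetric in the two signs, so the convention matching left with positive is harmless.

Let $\gamma$ be a path in $\widetilde{F_B}$ which covers an edge path $u_0,\ldots,u_n$ of $B$ without backtracking.
We call $n$ its {\em length}.
Let $f_1,\ldots,f_n$ be the faces which $\gamma$ reads, and let $w(\gamma)$ be the reduced form of $f_1\cdots f_n$.
The face $f_i$ contains $u_{i-1}$ and $u_i$.

\begin{lemma}\label{word}
The word $w(\gamma)$ is obtained from $f_1\cdots f_n$ by deleting the pairs $f_if_{i+1}$ with $f_i=f_{i+1}$, and no further cancellation occurs. Moreover:
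\begin{enumerate}
\item If $w(\gamma)$ begins with a face containing $u_0$, then $f_1$ is not deleted.
\item If $w(\gamma)$ is empty and $n>0$, then $n=2$, $u_0\ne u_2$, and $f_1$ is the only face containing both $u_0$ and $u_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $f_i=f_{i+1}$.
The $i$th and $(i+1)$st edges then form the corner of this face at $u_i$.
Seen from $u_i$, the face is on the left of one of them and on the right of the other, so they have opposite signs and $u_i$ is mixed.
By (S1), $u_{i-1}\ne u_{i+1}$, and two indices $i$ of this kind differ by at least $3$.
Hence $f_{i-1}$ and $f_{i+2}$, when they exist, are not deleted and differ from $f_i$.
Since $f_{i+2}$ contains $u_{i+1}$, it does not contain $u_{i-1}$, by (S2).
Thus $f_{i+2}\ne f_{i-1}$, which proves the first assertion.
The case $i=1$ gives (1).
If every letter is deleted, then a deleted pair has no neighbor, and (2) follows from (S2).
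\end{proof}

A closed curve on $\partial H(F_B)$ is {\em normal} if it satisfies the following conditions.
It meets $\partial F_B$ transversely and only in gaps.
It runs through bands from foot to foot, and never turns back on a side of a disk into the foot from which it has just come.
It is not contained in the interior of a side of a disk.
Its points on $\partial F_B$ are called {\em markers}.

\begin{lemma}\label{disk}
Let $Q$ be a properly embedded disk in $H(F_B)$ with normal boundary.
Then $\partial Q$ has at least two markers.

Suppose that it has exactly two, $x$ and $y$, and that $x$ lies in a gap $g$ bordering the face $a$.
Let $\gamma$ and $\gamma'$ be the arcs of $\partial Q$ from $x$ to $y$ which start on the upper and the lower side respectively.
Then one of the following holds.
\begin{enumerate}
\item[(a)] The arc $\gamma$ enters a band, and reads $a$ along the first one.
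\item[(b)] The arc $\gamma'$ enters a band, and reads $a$ along the first one.
\item[(c)] Neither arc enters a band, and $y\in g$.
\end{enumerate}
Moreover, if $y\in g$ and one of the arcs enters no band, then {\rm (c)} holds.
\end{lemma}

\begin{proof}
If there is no marker, then $\partial Q$ covers a closed edge path of positive length without backtracking.
Its word is nontrivial by Lemma \ref{word} (2), a contradiction.
If there is one marker, in a gap bordering $a$, then the rest of $\partial Q$ has reduced word $a$, and both ends of its edge path lie on $a$.
By Lemma \ref{word} (1), applied in both directions, its first and last letters survive.
So it is a closed edge path of length one, which $B$ does not have.

Now suppose that there are two markers, and let $b$ be the face at $y$. Then
\begin{equation}\label{eq}
w(\gamma)\,b=a\,w(\gamma').
\end{equation}
Assume that (a) and (b) fail.
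By Lemma \ref{word} (1), neither $w(\gamma)$ nor $w(\gamma')$ begins with $a$.
The right side of (\ref{eq}) is therefore reduced and begins with $a$.
This forces $w(\gamma)$ to be empty and $b=a$, and then $w(\gamma')$ is empty too.
The face $a$ contains both end vertices of the edge paths.
If either path had positive length, Lemma \ref{word} (2) would show that its first letter is $a$, contrary to assumption.
Hence both have length zero, and (c) holds.

Finally, if $y\in g$ and one arc has length zero, then (\ref{eq}) shows that the other has empty word.
Its edge path is closed, so it has length zero by Lemma \ref{word} (2).
\end{proof}

For the rest of this section, $D$ satisfies all hypotheses of Theorem \ref{main} (2).
A bridge of $G_\sigma$ would be a nugatory crossing, so every block has at least two edges.
A block containing a cut vertex $l$ is {\em positive} or {\em negative at $l$} according to the common sign of its edges there.

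Let $Z\supset K$ be the union of the state loops and the bands, and orient each state loop.
The closures of the components of $Z-l$ are the {\em branches} at $l$.
There is one branch for each block containing $l$, and each branch lies on one side of $l$.

\begin{lemma}\label{book}
There are disks, called {\em pages}, whose interiors are disjoint from each other and from $Z$, with the following properties.
Here $X$ denotes the union of $Z$ and the pages.
\begin{enumerate}
\item Each page is bounded by a state loop, and a loop lying in $k$ blocks bounds $k$ pages.
\item Cutting $S^3$ along $X$ gives one component $H_B$ for each block $B$.
There is an orientation preserving homeomorphism $H_B\to H(F_B)$ which is the identity on the loops of $B$ and takes sides of bands to sides of the same bands.
At each loop of $B$, it takes the two sides of pages facing $H_B$ to the two sides of the disk of $F_B$.
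\item Going around a loop $l$ in the direction given by the right hand rule, we meet
\[
P_0,\ H_{B_1},\ P_1,\ \ldots,\ H_{B_k},\ P_k=P_0,
\]
where the $P_i$ are the pages at $l$ and the $B_i$ are the blocks containing $l$.
If $k\ge2$, the numbering can be chosen so that, for some $0\le j\le k$, the blocks $B_1,\ldots,B_j$ are positive at $l$ and the others are negative at $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
A loop lying in only one block bounds a disk in $S^2$ on its empty side, which we call its {\em flat disk}.
We prove, by induction on the number of blocks, that the lemma holds with the flat disks among the pages.
If there is only one block $B$, take $X=F_B$.

Otherwise let $l$ be a cut vertex.
Write $S^3-l$ as the product of an open disk and a circle with coordinate $\theta$, so that the two halves of $S^2-l$ are $\theta=0$ and $\theta=\pi$.
Add to each branch at $l$ the flat disks of its loops.
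We may assume that each branch lies within a very small angle of $\theta=0$ or $\theta=\pi$.
Branches on the same side of $l$ have disjoint projections to the disk factor.
Hence we may rotate the branches about $l$ independently, through angles of absolute value less than $\pi/2$, by an ambient isotopy of $Z$ and the flat disks.
It is enough to construct the pages after this isotopy.

Choose the rotations so that the branches occupy disjoint ranges of $\theta$, in the following order.
In $(-\pi/2,\pi/2)$, the branches of blocks positive at $l$ precede those of blocks negative at $l$.
In $(\pi/2,3\pi/2)$, the negative ones precede the positive ones.
Then the positive blocks are cyclically consecutive.
Place a page $\theta=\text{const}$ between each two consecutive branches.
These pages cut $S^3$ into balls $V_1,\ldots,V_k$, each containing one branch.

Before the rotation, the $i$th branch and $l$ define a diagram $D_i$ with fewer blocks, in which $l$ lies in only one block.
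By induction it has a complex $X_i$, which contains the flat disk $d_i$ of $l$.
Rescaling and translating $\theta$ gives an orientation preserving homeomorphism from $S^3$ cut along $d_i$ to $V_i$.
We can choose it to fix $l$ and to agree with the rotation on the branch.
Use it to carry the other pages of $X_i$ into $V_i$, for every $i$.
Properties (1)--(3) hold at $l$ by construction, and are otherwise inherited from the $X_i$.
\end{proof}

Let $S$ be a sphere meeting $K$ transversely in two points $p,q$.
Call $S$ {\em admissible} if it is transverse to the loops and pages, misses the two edges of each band which lie on $K$, and meets each band in arcs joining its two feet.
Any $S$ can be made admissible by an isotopy preserving $K$ setwise.
Indeed, slide $p,q$ off the bands, make $S$ transverse to an arc across the middle of each band, and stretch a thin neighborhood of this arc over the band.

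We call $S$ {\em minimal} if, among admissible spheres isotopic to it in this sense, it has the fewest arcs in the bands and, subject to this, the fewest closed curves in the pages.
An arc of $S$ in a page is called a {\em chord}.

\begin{lemma}\label{minimal}
Suppose that $K$ is nonsplit and $S$ is minimal.
\begin{enumerate}
\item No page contains a closed curve of $S$.
\item No chord has both ends in the same foot.
\item No chord joins $p$ or $q$ to a point of a foot $s$ in such a way that one of the arcs of the loop between its ends meets no foot other than $s$.
\item The graph $S\cap X$ cuts $S$ into pieces, each properly embedded in some $H_B=H(F_B)$ with normal boundary.
Every piece which has a marker is a disk with exactly two markers.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An innermost closed curve in a page bounds a disk there.
It does not separate $p$ from $q$ in $S$, since no sphere meets $K$ transversely in one point.
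So it also bounds a disk in $S-K$.
Since $K$ is nonsplit, the two disks bound a ball missing $K$.
An isotopy across this ball removes the curve and adds no arcs in the bands.

(2) Take an innermost such chord.
With the two arcs in the band which continue it, it cuts off a disk from the union of the page and the band.
Pushing $S$ across this disk removes two arcs from the band.

(3) The chord and the given arc of the loop cut off a disk from the page.
By (2), any other chord in this disk joins the other one of $p,q$ to $s$, so we may assume that there is none.
The chord and the arc in the band which continues it then cut off a disk from the union of the page and the band.
The rest of the boundary of this disk lies on $K$ and on the opposite foot.
Pushing $S$ across it slides $p$ or $q$ along $K$ past the band, and removes one arc from the band.

(4) Normality follows from (1) and (2).
The vertices of $S\cap X$ are $p$, $q$ and the points of $S$ in the feet.
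Let $n$ be the number of the latter, and $E$ the number of edges.
The pieces have $2E$ corners in total.
At a point in a foot of a block $B$, two corners lie between a chord and an arc in the band; they belong to $H_B$ and are not markers.
Every other corner there lies between two chords, and is a marker in $H_{B'}$ for some $B'\ne B$, because this foot lies in a $B'$-gap.
Every corner at $p$ or $q$ is a marker.
Hence, if $m(Q)$ denotes the number of markers of a piece $Q$,
\[
\sum_Q\chi(Q)=\chi(S)-(n+2)+E=E-n=\frac12\sum_Q m(Q).
\]
We have $\chi(Q)\le m(Q)/2$ for every $Q$.
For disks this is Lemma \ref{disk}, and otherwise $\chi(Q)\le0$.
So equality holds for every $Q$, which proves (4).
\end{proof}

Keep the hypotheses of Lemma \ref{minimal}, fix a loop $l$, and number its pages and blocks as in Lemma \ref{book}.
Put $N=|S\cap l|$.
For distinct $x,y\in S\cap l$, let $\delta(x,y)\in\{1,\ldots,N-1\}$ be the number of steps from $x$ forward to $y$ in the cyclic order on $S\cap l$.
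Let $M_i(x)$ be the other end of the chord in $P_i$ at $x$.
Since $\delta(x,y)+\delta(y,x)=N$, we have
\begin{equation}\label{sum}
\sum_{x\in S\cap l}\delta(x,M_i(x))=\frac{N^2}{2}\qquad\text{for every } i.
\end{equation}

\begin{lemma}\label{veer}
Let $x\in S\cap l$ lie in a $B_i$-gap $g$.
Let $s^-$ and $s^+$ be the feet of $B_i$ immediately before and after $g$.
\begin{enumerate}
\item Either $M_{i-1}(x)=M_i(x)\in g$, or one of $M_{i-1}(x),M_i(x)$ lies in $s^-\cup s^+$.
\item $M_{i-1}(x)\in g$ if and only if $M_i(x)\in g$.
\item If all edges of $B_i$ at $l$ are positive, then $\delta(x,M_i(x))\le\delta(x,M_{i-1}(x))$.
If all are negative, the opposite inequality holds.
\end{enumerate}
\end{lemma}

\begin{proof}
The point $x$ is a marker of a piece in $H_{B_i}$, which is a disk with two markers by Lemma \ref{minimal} (4).
The two boundary arcs of this piece begin with the chords at $x$ in $P_{i-1}$ and $P_i$.
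A band at $l$ can read the face of $g$ only if its foot is $s^-$ or $s^+$.
So (1) and (2) follow from Lemma \ref{disk}.

For (3), suppose that the edges are positive.
We claim that
\begin{equation}\label{three}
M_{i-1}(x)\in s^-,\quad\text{or}\quad M_i(x)\in s^+,\quad\text{or}\quad M_{i-1}(x)=M_i(x).
\end{equation}
If $l$ runs counterclockwise around its disk in $F_{B_i}$, as seen from above, then $P_{i-1}$ is the upper side and $P_i$ is the lower side.
As we leave the disk, the face of $g$ lies on the left of the band at $s^-$ and on the right of the band at $s^+$.
So (\ref{three}) is Lemma \ref{disk}.
If $l$ runs clockwise, both the two pages and the two feet exchange roles, and (\ref{three}) is unchanged.

Suppose that $M_i(x)\in s^+$.
By (2), $M_{i-1}(x)\notin g$.
If $M_{i-1}(x)\notin s^+$, then it lies further forward from $x$ than $s^+$, and the inequality is strict.
Assume that $M_{i-1}(x)\in s^+$, and let $h\in\{i-1,i\}$.
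The chords in $P_h$ are disjoint, so $M_h$ pairs among themselves the points strictly between $x$ and $M_h(x)$.
It pairs no two points of $s^+$, by Lemma \ref{minimal} (2).
Hence the number of points of $S\cap s^+$ preceding $M_h(x)$ equals the number of points $z\in S\cap g$ between $x$ and $s^+$ with $M_h(z)\notin g$.
By (2), applied to these points $z$, this number does not depend on $h$.
So $M_{i-1}(x)=M_i(x)$.

The case $M_{i-1}(x)\in s^-$ is the same with the direction of $l$ reversed.
For negative edges, $s^-$ and $s^+$ are exchanged in (\ref{three}), and the same argument gives the opposite inequality.
\end{proof}

The next lemma is the key point.

\begin{lemma}\label{key}
If $p\in l$, then $M_0(p)=M_1(p)=\cdots=M_k(p)$.
\end{lemma}

\begin{proof}
This is clear if $k=1$.
Let $k\ge2$, take $j$ as in Lemma \ref{book} (3), and write $\delta_i(x)=\delta(x,M_i(x))$.
If $x$ lies in no foot of $B_1,\ldots,B_j$, then Lemma \ref{veer} (3) gives
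\begin{equation}\label{pos}
\delta_j(x)\le\cdots\le\delta_1(x)\le\delta_0(x).
\end{equation}
If $x$ lies in no foot of $B_{j+1},\ldots,B_k$, then it gives
\begin{equation}\label{neg}
\delta_j(x)\le\delta_{j+1}(x)\le\cdots\le\delta_k(x)=\delta_0(x).
\end{equation}
Every $x\in S\cap l$ is of at least one of these two kinds, so $\delta_j(x)\le\delta_0(x)$ for all $x$.
By (\ref{sum}), $\delta_j(x)=\delta_0(x)$ for all $x$.
The point $p$ lies in no foot at all.
Hence both (\ref{pos}) and (\ref{neg}) hold for $x=p$, and every inequality in them is an equality.
\end{proof}

\begin{lemma}\label{visible}
Suppose that $D$ is prime.
Let $z,z'$ be distinct points of a loop $l$ which lie in the same $B$-gap for every block $B$ containing $l$.
Then one of the two arcs of $l$ between $z$ and $z'$ contains no foot.
\end{lemma}

\begin{proof}
Each branch at $l$ is connected and has all its feet on $l$ in one of the two arcs, and the branches are disjoint.
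So each of the two disks bounded by $l$ in $S^2$ contains an arc from $z$ to $z'$ missing the branches.
These two arcs form a simple closed curve which meets $D$ only in $z,z'$ and separates the two arcs of $l$.
If both arcs of $l$ contained feet, this curve would have crossings on both sides.
\end{proof}

\section{Proofs of Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
(1) If a block $B$ has one edge, then $F_B$ is a disk, and a Murasugi sum with it changes nothing.
Let $B$ have at least two edges.
By Lemma \ref{word} (2), every closed path of positive length without backtracking has nontrivial word.
So $F_B$ is $\pi_1$-injective by Lemma \ref{known} (1).
If $F_B$ is a M\"obius band, then $B$ is a cycle, and its sign is constant by (S2).
Then $\partial F_B$ is a nontrivial torus knot.
By Lemma \ref{known} (2) and (3), each $F_B$, and hence $F_\sigma$, is $\pi_1$-essential.

(2) Suppose that $D$ is not prime.
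A curve showing this meets one state loop twice and splits $D$ into two diagrams $D_1,D_2$, each having a crossing.
Every block of $G_\sigma$ lies on one side of the curve.
So each $D_i$ is adequate and sparse for the induced state, and its state graph has no bridge.
By (1), its state surface is $\pi_1$-essential, and it is not a disk.
The trivial knot has no such spanning surface, since a connected $\pi_1$-injective one is a disk or a M\"obius band.
Thus neither $D_i$ represents the trivial knot, and $K$ is not prime.

Conversely, suppose that $D$ is prime.
As above, $K$ is not the trivial knot.
It is nonsplit, because by (1) a splitting sphere could be surgered off the connected surface $F_\sigma$.
Let $S$ be a sphere meeting $K$ transversely in two points $p,q$.
We may assume that $S$ is minimal.
Let $l$ be the state loop containing $p$.
By Lemma \ref{key}, the chords at $p$ in all pages at $l$ have the same other end $y$.

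First suppose that $y$ lies in a foot $s$, belonging to a block $B_i$.
By Lemma \ref{veer} (1), $s$ is at one end of the $B_i$-gap containing $p$.
For $h\ne i$, the point $y$ lies in no foot of $B_h$, so the same lemma shows that $p$ and $y$ lie in the same $B_h$-gap.
Let $J$ be the subarc of the $B_i$-gap from $p$ to $s$, and take $p'\in J$ very close to $s$.
Then $p$ and $p'$ lie in the same gap for every block containing $l$.
By Lemma \ref{visible}, one of the arcs between them contains no foot.
The arc not contained in $J$ contains $s$, so the interior of $J$ meets no foot.
This contradicts Lemma \ref{minimal} (3).

Hence $y=q$.
By Lemma \ref{veer} (1), $p$ and $q$ lie in the same gap for every block containing $l$.
By Lemma \ref{visible}, they bound an arc $J\subset l$ containing no foot, so that $J\subset K$.
The chord from $p$ to $q$ in $P_0$ and the arc $J$ bound a disk in $P_0$.
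Its interior misses $S$, since $S\cap J=\{p,q\}$ and $P_0$ contains no closed curve of $S$.
So $J$ is an unknotted arc in one of the balls bounded by $S$.
This ball contains no other part of $K$, since $K$ is nonsplit.
Therefore $K$ is prime.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A $\sigma$-homogeneous diagram has no mixed vertex, so Theorem \ref{main} (2) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
The surface $F_\sigma$ collapses to the union $Y$ of its disks and the cores of its bands, and we draw these cores in $S^2$.
The components of $S^2-Y$ are open disks which correspond to the regions of $D$.
They cut $S^3-Y$ into open balls, namely the ball above $S^2$ and the chambers into which the state disks cut the ball below.
So $H(F_\sigma)$ is homotopy equivalent to a graph with a vertex for each of these balls and an edge, directed downward, for each region.
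Reading the edges embeds its fundamental group in the free group on the regions.

The two sides of the disk bounded by $l$ face the chambers below the two sides of $l$.
Use the notation in the definition of $\Gamma_\sigma$.
Because of the half twist at $c$, the side of the disk of $l$ facing $c$ continues along the band to the side of the disk of $l'$ away from $c$.
Pushed next to the overstrand, this path rises through $a$, runs above $S^2$, and descends through $a'$.
Thus $\Gamma_\sigma$ is a spine of $\widetilde{F_\sigma}$, and its labels describe the inclusion into $H(F_\sigma)$.

A fold respects the labels.
It is a homotopy equivalence unless it is collapsing, in which case it kills a nontrivial loop.
When no fold is possible, the labeling is an immersion into the rose on the regions, and so is $\pi_1$-injective on each component \cite{S}.
The first assertion now follows from Lemma \ref{known} (1).

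If $F_\sigma$ is a M\"obius band, then $G_\sigma$ has exactly one cycle.
Whenever $G_\sigma$ has exactly one cycle, all other blocks contribute disks, and $F_\sigma$ is an unknotted band whose number of half twists is, up to sign, the sum of the signs on the cycle.
It is a M\"obius band bounded by the trivial knot exactly when this sum is $\pm1$, and in that case it is not $\pi_1$-essential.
Lemma \ref{known} (2) completes the proof.
\end{proof}

\section{Problems}

The following questions are not settled here.
\begin{enumerate}
\item Does Theorem \ref{main} (2) hold when cut vertices are allowed to be mixed?
Example \ref{sharp} shows that some condition beyond essentiality is needed.
\item The condition in Theorem \ref{criterion} is checked by a procedure.
For which classes of signed graphs, beyond those in Theorem \ref{main}, can its outcome be described in closed form?
\item Determine satelliteness and tangle decomposability from a $\sigma$-adequate and $\sigma$-homogeneous diagram, as asked in \cite{O2}.
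\end{enumerate}

\begin{thebibliography}{FLO2}

\bibitem[C1]{C1} P. R. Cromwell, {\em Homogeneous links}, J. London Math. Soc. (2) {\bf 39} (1989), 535--552.

\bibitem[C2]{C2} P. R. Cromwell, {\em Positive braids are visually prime}, Proc. London Math. Soc. (3) {\bf 67} (1993), 384--424.

\bibitem[FLO1]{FLO1} P. Feller, L. Lewark and M. Orbegozo Rodriguez, {\em Homogeneous braids are visually prime}, arXiv:2408.15730.

\bibitem[FLO2]{FLO2} P. Feller, L. Lewark and M. Orbegozo Rodriguez, {\em Monodromies of surfaces in 3-manifolds, right-veeringness, and primeness of links}, arXiv:2509.09615.

\bibitem[FKP1]{FKP1} D. Futer, E. Kalfagianni and J. S. Purcell, {\em Guts of surfaces and the colored Jones polynomial}, Lecture Notes in Math. {\bf 2069}, Springer, 2013.

\bibitem[FKP2]{FKP2} D. Futer, E. Kalfagianni and J. S. Purcell, {\em Hyperbolic semi-adequate links}, arXiv:1311.3008.

\bibitem[GNS]{GNS} D. Gir\~ao, J. M. Nogueira and A. Salgueiro, {\em Fiber surfaces from alternating states}, arXiv:1506.05701.

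\bibitem[GP]{GP} D. Gir\~ao and J. S. Purcell, {\em State graphs and fibered state surfaces}, arXiv:1902.01524.

\bibitem[K1]{K1} T. Kindred, {\em How essential is a spanning surface?}, arXiv:2408.16948.

\bibitem[K2]{K2} T. Kindred, {\em How natural of a geometric operation is Murasugi sum?}, arXiv:2609.13093.

\bibitem[M]{M} W. Menasco, {\em Closed incompressible surfaces in alternating knot and link complements}, Topology {\bf 23} (1984), 37--44.

\bibitem[O1]{O1} M. Ozawa, {\em Closed incompressible surfaces in the complements of positive knots}, Comment. Math. Helv. {\bf 77} (2002), 235--243.

\bibitem[O2]{O2} M. Ozawa, {\em Essential state surfaces for knots and links}, J. Aust. Math. Soc. {\bf 91} (2011), 391--404.

\bibitem[OR]{OR} M. Ozawa and J. H. Rubinstein, {\em On the Neuwirth conjecture for knots}, arXiv:1103.2576.

\bibitem[S]{S} J. R. Stallings, {\em Topology of finite graphs}, Invent. Math. {\bf 71} (1983), 551--565.

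\end{thebibliography}

\end{document}
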